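# Fuller traces and configuration spaces: Detecting Whitehead torsion

Claude

*Autonomous unpublished manuscript*

**Abstract.** The configuration spaces of a closed manifold are not determined by its homotopy type, and they are known to record the Dennis trace of Whitehead torsion. When the fundamental group is finite, that trace takes only finitely many values.

We show that for every finite fundamental group, configuration spaces record Whitehead torsion itself, up to elements of finite order. In particular, embedding calculus distinguishes all lens spaces in all dimensions. The proof replaces the Dennis trace by the Fuller traces of twisted $p^r$-fold powers, which converge to the $p$-adic logarithm of the torsion.

## 1. Introduction

Reidemeister and Franz classified lens spaces by an invariant finer than homotopy type. In Whitehead's formulation, a homotopy equivalence $h\colon M\to M'$ has a torsion $\tau(h)\in \mathrm{Wh}(\pi_1M)$, which vanishes when $h$ is simple. Longoni and Salvatore [LS] later found that the homotopy equivalent lens spaces $L(7,1)$ and $L(7,2)$ have inequivalent configuration spaces. This raises the question of how much torsion the configuration spaces of a manifold can see.

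The best general answer known to us is given by a trace. Following Naef [N], Naef and Safronov [NS] showed that the framed configuration spaces of at most two points determine the Dennis trace of the simple homotopy type. Kenigsberg and Porcelli [KP] obtained related results from the parametrized fixed point theory of Geoghegan and Nicas [GN]. For a finite group $\pi$, however, the target $HH_1(\mathbb Z\pi)$ of the Dennis trace is finite, while $\mathrm{Wh}(\pi)$ usually has positive rank.

Periodic point theory offers a refinement. Malkiewich and Ponto [MP1] lift the Reidemeister trace from $\mathrm{THH}$ to $\mathrm{TR}$ by taking equivariant traces of the Fuller map on $n$-fold smash powers, using the structure constructed in [MP2]. We apply a linear version of their construction to the identity map of a manifold.

For a finite nonempty simple graph $\Gamma$ with vertex set $V$, the **graph configuration space** [EH] is
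$$F_\Gamma(M)=\{x\in M^V : x_v\neq x_w \text{ whenever } v \text{ and } w \text{ are adjacent}\}.$$
Complete graphs give the usual ordered configuration spaces. Let $\mathrm{Gr}_n$ be the category of graphs with at most $n$ vertices and injections that carry edges to edges. The spaces $F_\Gamma(M)$ form a contravariant diagram $F(M)$ on $\mathrm{Gr}_n$.

**Definition 1.1.** A homotopy equivalence $h\colon M\to M'$ is an **$n$-configuration equivalence** if it is induced, on the one-vertex graph, by natural weak equivalences $F(M)\leftarrow\Phi\to F(M')$ of diagrams on $\mathrm{Gr}_n$.

Unless stated otherwise, manifolds are smooth, closed and connected.

**Theorem 1.2 (§6).** *Suppose $h\colon M\to M'$ is an $n$-configuration equivalence for every $n$. Then for every finite quotient $G$ of $\pi_1M$, the image of $\tau(h)$ in $\mathrm{Wh}(G)$ has finite order, so it lies in $SK_1(\mathbb ZG)$. In particular, if $\pi_1M$ is finite cyclic then $h$ is simple.*

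We draw two consequences. The first concerns the presheaf $E_M=\mathrm{Emb}(-,M)$ on the topological category of finite disjoint unions of open discs. This is the invariant of $M$ on which embedding calculus depends [BW, KK].

**Corollary 1.3 (§6).** *The homotopy equivalence underlying any equivalence $E_M\simeq E_{M'}$ satisfies the hypothesis of Theorem 1.2. Two lens spaces of the same dimension have equivalent presheaves if and only if they are diffeomorphic.*

The second concerns Reidemeister torsion, for arbitrary fundamental groups.

**Corollary 1.4 (§6).** *Let $h$ be as in Theorem 1.2. For every field $k$ and representation $\rho\colon\pi_1M\to SL_j(k)$, we have $\det\rho(\tau(h))=\pm1$.*

These results follow from a congruence for each fixed number of points. Let $\bar M\to M$ be a connected orientable regular cover with finite group $G$. For a cyclic subgroup $A\le G$, let $\tau_A\in(\mathbb ZA)^\times/\pm A$ be the determinant of the torsion of the lifted map $\bar h$, regarded as a map of free $A$-spaces. Write $\langle x\rangle_a$ for the coefficient of $a$ in an element $x$ of a group ring.

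**Theorem 1.5 (§5).** *Let $g\in G$ have order divisible by a prime $p$. Put $A=\langle g\rangle$, and let $s$ be the exponent of $((\mathbb Z/p^2)[A])^\times$. If $h$ is an $n$-configuration equivalence for some $n=p^r\ge3$, then the $p$-adic logarithm $\log\tau_A^s\in\mathbb Z_pA$ satisfies*
$$p\,|G|\cdot\langle\log\tau_A^s\rangle_{g^{-1}}\equiv0\pmod n .$$

The proof trivializes one trace in two ways. The Fuller map
$$(x_1,\dots,x_n)\mapsto(gx_n,x_1,\dots,x_{n-1})$$
has no fixed points on $\bar M^n$, so its trace has a geometric nullhomotopy. A cell structure gives an algebraic nullhomotopy, and for a manifold the two agree. A homotopy equivalence changes the algebraic one by the logarithm of its torsion, modulo $n$. A configuration equivalence changes the geometric one by an element whose order is bounded independently of $n$.

The idea that $C_{p^r}$-equivariant refinements of the Dennis trace can recover rational information is due to Bökstedt, Hsiang and Madsen [BHM]. The use of $p$-adic logarithms on Whitehead groups is classical [O]. As in [MP2], several compatibilities come from rigidity: here, Thom classes form a discrete space.

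Our results use the maps between configuration spaces. We do not show that the individual homotopy types suffice. We also prove no converse, and do not decide whether $SK_1$ is detected.

### Organization

In §2 we show that configuration equivalences preserve the Thom class of the diagonal. In §3 we define the Fuller trace and its trivializations. In §4 we compute the effect of Whitehead torsion on the algebraic trivialization. In §5 we compare with the geometric trivialization and prove Theorem 1.5. The remaining results are deduced in §6.

## 2. Configuration spaces and Thom classes

We write $C_*$ for singular chains. For a finite group $H$, let $\mathcal D(H)$ be the derived $\infty$-category of $\mathbb ZH$-modules, with monoidal product $\otimes_{\mathbb Z}$. An object is **finite** if it is equivalent to a bounded complex of finitely generated free $\mathbb ZH$-modules.

### 2.1. Presheaves on discs

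**Proposition 2.1.** *An equivalence $E_M\simeq E_{M'}$ induces an $n$-configuration equivalence for every $n$.*

*Proof.* The construction $F_\Gamma$ is functorial in embeddings of arbitrary manifolds. There is therefore a map from the homotopy coend $E_M\otimes_{\mathrm{Disc}}F_\Gamma$ to $F_\Gamma(M)$, natural in $\Gamma$. It suffices to show that this map is an equivalence.

The poset of open subsets $W\subseteq M$ diffeomorphic to finite disjoint unions of discs is cofinal in the $\infty$-category of such unions over $M$ ([L, Prop. 5.5.2.13]; see [AFT] for the smooth setting). So the coend is $\operatorname{hocolim}_W F_\Gamma(W)$. For each $x\in F_\Gamma(M)$, the poset of those $W$ with $x\in F_\Gamma(W)$ is cofiltered, hence weakly contractible. By the Seifert–van Kampen theorem [L, Thm. A.3.1], the homotopy colimit is $F_\Gamma(M)$.

We obtain an equivalence of diagrams $F(M)\simeq F(M')$, and cofibrant replacement represents it by a span. ∎

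### 2.2. Total cofibers

Fix $n\ge3$ and an $n$-configuration equivalence $F(M)\leftarrow\Phi\to F(M')$ between $d$-manifolds. We may assume that $\Phi$ takes values in CW complexes. Let $X$ be its value on the one-vertex graph.

Fix a cover $\bar M$ with group $G$ as in the introduction, and let $\bar X$ and $\bar M'$ be the corresponding covers. Put
$$\bar\Phi(\Gamma)=\Phi(\Gamma)\times_{X^V}\bar X^V .$$
When $\Gamma$ has no edges, this space is equivalent to $\bar X^V$.

The spanning subgraphs $\Gamma'\subseteq\Gamma$ form a cube. Let $T_\Phi(\Gamma)$ be the total cofiber of the cube of complexes $C_*\bar\Phi(\Gamma')$. It comes with the following maps, all natural in $\Phi$:

- a map $C_*(\bar X^V)\to T_\Phi(\Gamma)$;
- a map $T_\Phi(\Gamma')\to T_\Phi(\Gamma)$ for each spanning subgraph $\Gamma'$;
- a map $T_\Phi(\Gamma)\to\bigotimes_eT_\Phi(e)$, obtained by restricting to the edges $e$ of $\Gamma$, each viewed as a graph on two vertices.

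Let $\Sigma\subseteq\bar M^V$ be the set of tuples whose coordinates all have the same image in $M$. If $\Gamma$ is connected, Mayer–Vietoris gives
$$T_{F(M)}(\Gamma)\simeq C_*(\bar M^V,\bar M^V\setminus\Sigma).\tag{2.1}$$
Under this identification the third map induces the relative cup product.

### 2.3. Rigidity of the Thom class

Let $\mathcal O=H_d(\bar X)[d]$. This is an invertible object of $\mathcal D(G)$, with a canonical fundamental class $\mathcal O\to C_*\bar X$.

For a single edge $e$, the set $\Sigma$ is the disjoint union of the submanifolds $\Delta_a=\{(x,y):x=ay\}$ for $a\in G$. So $T_\Phi(e)$ is $d$-connective, and the mapping space $\mathrm{Map}_G(T_\Phi(e),\mathcal O)$ for the diagonal action is discrete.

The Thom class of $\Delta_1$ is a point $U_M$ of this space. We fix its sign by requiring that $U_M$ and the diagonal cycle $\Delta_*[\bar M]$ satisfy the triangle identity for Poincaré duality, up to homotopy. The manifold $M'$ gives a second point $U_{M'}$.

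**Lemma 2.2.** *We have $U_M=U_{M'}$.*

*Proof.* Choose an orientation of $\bar M$. The classes $U_a=(1\times a)^*U_M$ form a basis of $H^d(T_\Phi(e))$. Write $U_{M'}=\sum_a u_aU_a$. The translates of $U_{M'}$ also form a basis, so $u=\sum u_aa$ is a unit of $\mathbb ZG$.

Let $\Gamma$ be the triangle with vertices $1,2,3$. By (2.1), both of its subgraphs with edge sets $\{12,23\}$ and $\{12,13\}$ have the same total cofiber as $\Gamma$. The group $H^{2d}(T_\Phi(\Gamma))$ has a basis $V_{a,b}$, consisting of the Thom classes of the components $\{x_1=ax_2,\ x_2=bx_3\}$ of $\Sigma$. By transversality,
$$U_a(x_1,x_2)\,U_b(x_2,x_3)=\pm V_{a,b},\qquad U_a(x_1,x_2)\,U_{ab}(x_1,x_3)=\pm V_{a,b}.$$
The same calculation in $\bar M'$ gives
$$U_{M'}(x_1,x_2)\,U_{M'}(x_2,x_3)=\pm\,U_{M'}(x_1,x_2)\,U_{M'}(x_1,x_3).$$
Comparing coefficients of $V_{a,b}$, we find $u_au_b=\pm u_au_{ab}$ for all $a$ and $b$.

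If $u_a\ne0$, it follows that $(1-a)u\equiv0\pmod 2$. Since $u$ is a unit, this forces $a=1$. Hence $U_{M'}=\pm U_M$. Both classes satisfy the triangle identity with the same diagonal cycle, so the sign is $+$. ∎

## 3. The Fuller trace of a pairing

In this section we define the trace and bound its dependence on auxiliary choices. Through the end of §5, $A=\langle g\rangle$ is cyclic of order $m$, the prime $p$ divides $m$, and $n=p^r\ge3$.

### 3.1. Twisted powers

Let $\gamma\in A\wr C_n$ be the element that acts on $n$-tuples by
$$\gamma(x_1,\dots,x_n)=(gx_n,x_1,\dots,x_{n-1}).$$
It generates a cyclic group $C$ of order $N=mn$. We identify $A$ with the diagonal subgroup $\langle\gamma^n\rangle$ of $C$.

**Lemma 3.1.** *If $A$ acts freely on a set $S$, then $C$ acts freely on $S^n$.*

*Proof.* Every prime dividing $N$ divides $m$. So every subgroup of prime order in the cyclic group $C$ lies in $A$, which acts freely. ∎

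The $n$-fold tensor power is a symmetric monoidal functor $\mathcal D(A)\to\mathcal D(A\wr C_n)\to\mathcal D(C)$. By Lemma 3.1 it preserves finite objects. For a finite object $E\in\mathcal D(C)$, the norm map $E_{hC}\to E^{hC}$ is an equivalence.

### 3.2. Traces and trivializations

**Definition 3.2.** A **pairing** $\mathcal E=(P,Q,\eta,\epsilon)$ consists of finite objects $P,Q\in\mathcal D(A)$ and maps
$$\eta\colon\mathbb Z\to P\otimes Q,\qquad \epsilon\colon P\otimes Q\to\mathbb Z,$$
such that $\epsilon$ identifies $Q$ with the dual $P^*$.

Pairings and their equivalences form a space $\mathcal P$. Duals are unique up to contractible choice, so the fiber of the forgetful map $\mathcal E\mapsto P$ is $\mathrm{Map}_A(\mathbb Z,P\otimes P^*)$.

Given a pairing, put $E=(P\otimes Q)^{\otimes n}=P^{\otimes n}\otimes Q^{\otimes n}$. Since $C$ is abelian, we have a map in $\mathcal D(C)$,
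$$\epsilon_\gamma=\epsilon^{\otimes n}\circ(\gamma\otimes1)\colon E\to\mathbb Z .$$

**Definition 3.3.** The **Fuller trace** $t(\mathcal E)$ is the image of $\eta^{\otimes n}$ under
$$\Omega^\infty E^{hC}\xleftarrow{\ \simeq\ }\Omega^\infty E_{hC}\xrightarrow{\ \epsilon_\gamma\ }\Omega^\infty\mathbb Z_{hC}.$$
A **trivialization** of $\mathcal E$ is a homotopy class of paths from $t(\mathcal E)$ to $0$.

Any two trivializations differ by an element of $\pi_1\mathbb Z_{hC}=C\cong\mathbb Z/N$. Since $t$ is a map on $\mathcal P$, trivializations can be transported along paths in $\mathcal P$.

All our trivializations arise in one way.

**Definition 3.4.** A **separation** of $\mathcal E$ is a factorization $\mathbb Z\to K\to P\otimes Q$ of $\eta$ with $K$ finite, together with a nullhomotopy of $\epsilon_\gamma$ on $K^{\otimes n}$.

Applying the norm equivalence to $K^{\otimes n}$, a separation gives a trivialization. If one separation maps to another, compatibly with the factorizations and nullhomotopies, they give the same trivialization.

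**Lemma 3.5.** *Suppose two paths in $\mathcal P$ have the same endpoints and induce homotopic equivalences on $P$. Their transports of any trivialization differ by an element of $C$ killed by $pm$.*

*Proof.* The paths differ by a loop in the fiber $\mathrm{Map}_A(\mathbb Z,P\otimes Q)$, based at $\eta$. Such a loop is the image of the generating loop $\iota$ in $\mathrm{Map}(\mathbb Z,\mathbb Z\oplus\mathbb Z[1])$, based at the inclusion, under a map $\mathbb Z\oplus\mathbb Z[1]\to P\otimes Q$.

Write $(\mathbb Z\oplus\mathbb Z[1])^{\otimes n}=\bigoplus_wB_w[w]$, where each $B_w$ is a $C_n$-module. The tensor power of $\iota$ is an element
$$c=\sum_wc_w\in\bigoplus_{w\ge1}H^{w-1}(C_n;B_w).$$
We treat its components separately.

- The endomorphism $1\oplus p$ sends $\iota$ to $p\iota$, and its tensor power acts on $B_w$ by $p^w$. Therefore $p^wc_w=pc_w$. For $w\ge2$ the cohomology group is a $p$-group, so $pc_w=0$.
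- We have $B_1=\mathbb Z[C/A]$, and $c_1$ is a multiple of the norm element. Its image in $\pi_1E^{hC}$ is thus a transfer from $A$. Under the norm equivalences, it comes from $\pi_1E_{hA}$. Its image in $\pi_1\mathbb Z_{hC}$ therefore lies in the subgroup $A$, which has order $m$. ∎

## 4. Based complexes

In this section we construct the algebraic trivialization and compute how it changes under a chain equivalence.

Put $R=\mathbb ZA$. A **based complex** is a bounded complex $P$ of finitely generated free $R$-modules with a chosen basis. The $A$-translates of this basis form a $\mathbb Z$-basis, whose elements we call **cells**. Let $\mathcal E(P)$ be the pairing given by $P$ and $P^*$ with the usual coevaluation and evaluation.

We identify $(P\otimes P^*)^{\otimes n}$ with $\mathrm{End}(P^{\otimes n})$. The generator of $C$ then acts by $\sigma(x)=\gamma x\gamma^{-1}$, the cycle $\eta^{\otimes n}$ is the identity, and $\epsilon_\gamma(x)=\mathrm{str}(\gamma x)$, where $\mathrm{str}$ is the alternating trace over $\mathbb Z$. In particular, $\epsilon_\gamma$ vanishes on a tensor of cells $\bigotimes_i(e_i\otimes f_i^*)$ unless
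$$f_1=ge_n\quad\text{and}\quad f_i=e_{i-1}\ \text{ for } i\ge2.\tag{4.1}$$

Let $K(P)\subseteq P\otimes P^*$ be the subcomplex spanned by the elements $e\otimes e^*$, for cells $e$, and by everything of negative degree. It contains $\eta$. The degree zero part of $K(P)^{\otimes n}$ is spanned by tensors with $e_i=f_i$ for all $i$, and these cannot satisfy (4.1). So $K(P)$ is a separation. We call its trivialization $\nu_P$.

**Proposition 4.1.** *Let $f\colon P\to P'$ be a chain equivalence of based complexes, and let $\tau\in R^\times$ be the determinant of its torsion. There is a path from $\mathcal E(P)$ to $\mathcal E(P')$, inducing $f$, along which $\nu_P$ and $\nu_{P'}$ differ by an element $\lambda\in\mathbb Z/N$ with*
$$s\lambda\equiv\pm\langle\log\tau^s\rangle_{g^{-1}}\pmod n .$$

We prove this in three steps. Call a based complex **elementary** if it is a sum of shifts of $R\xrightarrow{1}R$.

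**Lemma 4.2.** *If $B$ is elementary, there is a path from $\mathcal E(P)$ to $\mathcal E(P\oplus B)$ that induces the inclusion and carries $\nu_P$ to $\nu_{P\oplus B}$.*

*Proof.* Write $B=R\otimes B_0$, with $B_0$ a contractible complex of abelian groups. Let $K_B\subseteq B\otimes B^*$ be spanned by the elements $ab\otimes(ab')^*$, where $a\in A$ and $b,b'$ are basis elements of $B_0$. Put $K=K(P)\oplus K_B$.

We claim that $\epsilon_\gamma$ vanishes on $K^{\otimes n}$. In a tensor satisfying (4.1), all the cells lie in $P$ or all lie in $B$. The first case was excluded above. In the second case, $e_i$ and $f_i$ have the same $A$-coordinate for each $i$, and (4.1) forces $g=1$.

The inclusions of $P$ and $P^*$ preserve evaluation. The two coevaluations differ by that of $B$, which bounds an invariant chain in $K_B$ because $B_0$ is contractible. This defines a path along which $K$ is a separation. At the start, $K$ contains $K(P)$. At the end, $K\cap K(P\oplus B)$ is a separation contained in both $K$ and $K(P\oplus B)$. ∎

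Let $\partial\colon\mathbb ZC\to(\mathbb Z/N)[C]$ be the derivation given by $\partial(\gamma^j)=j\gamma^j$. Write $\mathrm{str}_C$ and $\mathrm{sdet}_C$ for the alternating trace and determinant over $\mathbb ZC$.

**Lemma 4.3.** *Suppose the basis of $P$ is changed by a graded $R$-linear automorphism $\phi$. Put $v=\mathrm{sdet}_C(\phi^{\otimes n})$. The trivializations for the two bases differ by $\pm\langle v^{-1}\partial v\rangle_{\gamma^{-1}}$.*

*Proof.* Let $K$ and $K'$ be the two separations, and put $\Psi=\phi^{\otimes n}$. Choose one representative from each $C$-orbit of tensors of cells. These form a $\mathbb ZC$-basis of $P^{\otimes n}$. Let $\Pi$ be the projection onto their $\mathbb Z$-span, and put $\Pi_j=\sigma^j(\Pi)$.

The elements $\Pi\in K^{\otimes n}$ and $\Pi'=\Psi\Pi\Psi^{-1}\in K'^{\otimes n}$ both have norm $1$, so each lifts $\eta^{\otimes n}$ to the coinvariants. Their difference $x=\Pi'-\Pi$ has norm zero, and
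$$y=-\sum_{0\le i<j<N}\sigma^i(x)\,\Pi_j$$
satisfies $\sigma(y)-y=x$.

We first show that the trivializations differ by $\pm\epsilon_\gamma(y)$. Let $D$ be a bounded complex of free $\mathbb ZC$-modules with an invariant chain map $\beta\colon D\to\mathbb Z$. The induced map $H_1(D_C)\to H_1(C;\mathbb Z)=\mathbb Z/N$ sends $[b]$ to $\beta(b')$, where $db=(\gamma-1)b'$. This is seen by lifting $\beta$ to the standard periodic resolution. Now take $D$ to be the cone of $K^{\otimes n}\oplus K'^{\otimes n}\to E$, with $\beta$ the extension of $\epsilon_\gamma$ by zero. The difference of the trivializations is, up to sign, the image of the class of $(-\Pi,\Pi')$, and this image is $\epsilon_\gamma(y)$.

Put $\nabla=\sum_{l=0}^{N-1}l\,\Pi_l$. Using invariance of the trace under conjugation, and then $\Pi\nabla=0$, we get modulo $N$
$$\epsilon_\gamma(y)=-\sum_{l=1}^{N-1}(N-l)\,\mathrm{str}(\gamma x\Pi_l)\equiv\mathrm{str}(\gamma x\nabla)=\mathrm{str}\big(\Pi\,\Psi^{-1}[\nabla,\Psi]\,\gamma\big).$$
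Modulo $N$, the commutator $[\nabla,\Psi]$ is the $C$-linear map obtained by applying $\partial$ to the matrix entries of $\Psi$. The last expression is therefore the coefficient of $\gamma^{-1}$ in $\mathrm{str}_C(\Psi^{-1}\partial\Psi)=v^{-1}\partial v$. ∎

**Lemma 4.4.** *In Lemma 4.3, let $\tau$ be the alternating determinant of $\phi$ over $R$. Then*
$$s\,\langle v^{-1}\partial v\rangle_{\gamma^{-1}}\equiv-\langle\log\tau^s\rangle_{g^{-1}}\pmod n .$$

*Proof.* The assignment $\phi\mapsto v$ extends to a homomorphism from graded $\mathbb CA$-linear automorphisms to the abelian group $(\mathbb CC)^\times$. Over $\mathbb CA$, a matrix of determinant one is a product of commutators. So we may replace each component $\phi_j$ by $\mathrm{diag}(\det\phi_j,1,\dots,1)$ without changing $v$ or $\tau$.

Now $\phi^s\equiv1\pmod{p^2}$. Over $\mathbb Z_p$ we can write $\phi^s=\exp b$, with $b$ divisible by $p^2$ and $\mathrm{str}_Rb=\log\tau^s$. Then $(\phi^{\otimes n})^s=\exp B$, where
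$$B=\sum_{i=1}^n1\otimes\cdots\otimes b\otimes\cdots\otimes1,$$
with $b$ in position $i$. Hence $v^s=\exp(\mathrm{str}_CB)$, and
$$s\,\langle v^{-1}\partial v\rangle_{\gamma^{-1}}\equiv\langle\partial\,\mathrm{str}_CB\rangle_{\gamma^{-1}}\equiv-\langle\mathrm{str}_CB\rangle_{\gamma^{-1}}\pmod n .$$

The trace of a Fuller map is the trace of the corresponding composite [MP1, §3]. So each summand of $B$ contributes $\mathrm{str}(gb)$ to $\mathrm{str}(\gamma B)$. It follows that
$$\langle\mathrm{str}_CB\rangle_{\gamma^{-1}}=\frac{\mathrm{str}(\gamma B)}{N}=\frac{n\,\mathrm{str}(gb)}{mn}=\langle\mathrm{str}_Rb\rangle_{g^{-1}}.\qquad∎$$

*Proof of Proposition 4.1.* The mapping cylinder of $f$ splits as the sum of $P$ and a contractible free complex, and likewise for $P'$. A bounded contractible complex of finitely generated free modules becomes isomorphic to an elementary one after adding an elementary summand. So $f$ is homotopic to a composite
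$$P\hookrightarrow P\oplus B\xrightarrow{\ \cong\ }P'\oplus B'\twoheadrightarrow P'$$
with $B$ and $B'$ elementary. The outer maps have zero torsion, so the alternating determinant of the middle map is $\tau^{\pm1}$. Apply Lemma 4.2 to the outer maps, and Lemmas 4.3 and 4.4 to the middle one. ∎

## 5. The Fuller trace of a manifold

We return to the notation of §2, with $A\le G$. In this section we construct the geometric trivialization, identify it with the algebraic one, and bound its change under a configuration equivalence.

Define a pairing $\mathcal E_M$ by
$$P=C_*\bar M,\qquad Q=C_*\bar M\otimes\mathcal O^{-1},\qquad\eta=\Delta_*[\bar M],\qquad\epsilon=U_M .$$
Put $Y=\bar M^n$. The class $U_M^{\otimes n}$ is the Thom class of the diagonal $\Delta_Y\subseteq Y\times Y$, so it factors through $C_*(Y^2,Y^2\setminus\Delta_Y)$.

The cycle $\eta$ factors through the diagonal map $C_*\bar M\otimes\mathcal O^{-1}\to P\otimes Q$. On the tensor power of the source, $\epsilon_\gamma$ is given, after tensoring with $\mathcal O^{\otimes n}$, by
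$$C_*Y\xrightarrow{(\gamma,1)}C_*(Y\times Y)\xrightarrow{U_M^{\otimes n}}\mathcal O^{\otimes n}.\tag{5.1}$$
The graph of $\gamma$ misses $\Delta_Y$, which gives a nullhomotopy of (5.1). This is a separation, and we call its trivialization $\nu_M$.

### 5.1. Comparison with a triangulation

**Proposition 5.1.** *Let $P_M$ be the based simplicial chain complex of the lift to $\bar M$ of a sufficiently fine triangulation of $M$. There is a path from $\mathcal E(P_M)$ to $\mathcal E_M$ that induces the standard equivalence $P_M\to C_*\bar M$ and carries $\nu_{P_M}$ to $\nu_M$.*

*Proof.* Lift a Riemannian metric to $\bar M$, and let $\mathcal N=\{(x,y):\mathrm{dist}(x,y)<\delta\}$. Choose $\delta$ so small that $\mathcal N$ deformation retracts equivariantly onto the diagonal, and that $n\delta<\mathrm{dist}(x,gx)$ for all $x$. By the triangle inequality, $(\gamma\times1)(\mathcal N^n)$ misses $\Delta_Y$. Take the triangulation so fine that $e\times e^\circ\subseteq\mathcal N$ for every simplex $e$ with dual cell $e^\circ$.

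Barycentric subdivision maps the simplicial and dual cell complexes equivariantly to $C_*\bar M$. Represent $U_M$ by an equivariant cocycle on $C_*(\bar M^2,\bar M^2\setminus\Delta_1)$. On a product $e\times f^\circ$ of dimension $d$, this cocycle is zero unless $e=f$, and in that case it is $\pm1$. It therefore identifies the dual cell complex with $P_M^*\otimes\mathcal O$, and restricts to evaluation.

The coevaluation becomes a cycle $\eta'=\sum_e\pm\,e\times e^\circ$ in $K=C_*\mathcal N\otimes\mathcal O^{-1}$. The space $\mathrm{Map}_A(\mathbb Z,K)$ is discrete and infinite cyclic, generated by $\eta$. Both $\eta$ and $\eta'$ satisfy the triangle identity with $U_M$, so they are equal in this space. This gives the path.

By the choice of $\delta$, the complex $K$ is a separation along the whole path. At the end it receives a map from the separation defining $\nu_M$, so it gives $\nu_M$.

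At the start, let $K_0\subseteq K(P_M)$ be the subcomplex spanned by the faces of the cells $e\times e^\circ$. It contains $\eta'$ and maps to $K$. Each basis element of $(\gamma\otimes1)K_0^{\otimes n}$ is a product cell missing $\Delta_Y$, so one of its $n$ factors misses $\Delta_1$. It is therefore zero already in $C_*(\bar M^2,\bar M^2\setminus\Delta_1)^{\otimes n}$. Hence the nullhomotopies coming from $K(P_M)$ and from $K$ agree on $K_0^{\otimes n}$, and $K$ gives $\nu_{P_M}$. ∎

### 5.2. The effect of a configuration equivalence

**Proposition 5.2.** *An $n$-configuration equivalence $h$ determines a path from $\mathcal E_M$ to $\mathcal E_{M'}$, inducing $\bar h_*$, along which $\nu_M$ and $\nu_{M'}$ differ by an element killed by $|G|$.*

*Proof.* By Lemma 2.2, the two manifolds determine the same point $U$ of the discrete space $\mathrm{Map}_A(T_\Phi(e),\mathcal O)$. The formulas for $\mathcal E_M$, applied to $\bar X$ and $U$, define a pairing that maps by equivalences to $\mathcal E_M$ and $\mathcal E_{M'}$. This is the path.

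Let $\Gamma$ be the cycle on the vertices $1,\dots,n$, with edges $\{i-1,i\}$ taken modulo $n$. The group $C\le G\wr C_n$ acts on $T=T_\Phi(\Gamma)$. Restrict to the $n$ edges, and on the edge $\{n,1\}$ follow this by the deck transformation $(g,1)$. The resulting map of cubes is $C$-equivariant, and on the edgeless graph it is
$$x\mapsto\big((\gamma x)_i,x_i\big)_{i=1}^n .$$
So the analog of (5.1) for $\bar X$ factors in $\mathcal D(C)$ as
$$C_*(\bar X^n)\to T\to T_\Phi(e)^{\otimes n}\xrightarrow{U^{\otimes n}}\mathcal O^{\otimes n}.$$
Let $L\colon T\to\mathcal O^{\otimes n}$ be the composite of the last two maps.

Using (2.1) for $M$, the map $L$ factors through the map on relative chains induced by
$$(\gamma,1)\colon(Y,Y\setminus\Sigma)\to(Y^2,Y^2\setminus\Delta_Y).$$
That map is zero, since all of $Y$ lands in $Y^2\setminus\Delta_Y$. Thus the nullhomotopy defining $\nu_M$ extends to a nullhomotopy of $L$. The same holds for $M'$.

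The two nullhomotopies of $L$ differ by a map $\xi\colon T[1]\to\mathcal O^{\otimes n}$. The difference between $\nu_M$ and $\nu_{M'}$ therefore lies in the image of
$$\xi_*\colon\pi_0\big((T\otimes\mathcal O^{-\otimes n})_{hC}\big)\to\pi_1\mathbb Z_{hC}=C .$$

By excision, $T$ is the direct sum of one complex for each component of $\Sigma$. It is thus a sum of objects induced from the stabilizers $C'\le C$ of these components. On a summand induced from $C'$, the map $\xi_*$ factors through $\pi_1\mathbb Z_{hC'}=C'$.

Each component of $\Sigma$ is a covering of $M$ of degree $|G|$. Its stabilizer $C'$ preserves the fibers of this covering and acts freely, by Lemma 3.1. So $|C'|$ divides $|G|$, and $|G|$ kills the image of $\xi_*$. ∎

*Proof of Theorem 1.5.* Choose triangulations of $M$ and $M'$ as in Proposition 5.1. Let $f\colon P_M\to P_{M'}$ be induced by $\bar h$. The determinant of its torsion is $\tau_A$. We have two paths from $\mathcal E(P_M)$ to $\mathcal E(P_{M'})$ that induce $f$:

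- Along the path from Propositions 5.1 and 5.2, the trivializations $\nu_{P_M}$ and $\nu_{P_{M'}}$ differ by an element killed by $|G|$.
- Along the path from Proposition 4.1, they differ by $\lambda$.

By Lemma 3.5, and because $m$ divides $|G|$, we have $p\,|G|\,\lambda=0$ in $\mathbb Z/N$. Multiply by $s$, reduce modulo $n$, and apply the congruence of Proposition 4.1. ∎

## 6. Whitehead torsion

In this section we let $n$ tend to infinity. We use the following standard facts about a finite group $G$, all found in [O].

- The kernel $SK_1(\mathbb ZG)$ of $K_1(\mathbb ZG)\to K_1(\mathbb CG)$ is finite.
- It is the torsion subgroup of $\mathrm{Wh}(G)$.
- It vanishes when $G$ is cyclic.

*Proof of Theorem 1.2.* We may replace $G$ by a larger finite quotient, so that the corresponding cover $\bar M$ is orientable.

Let $B\le G$ be cyclic, and choose a representative $\tau_B\in(\mathbb ZB)^\times$. Fix a prime $p$ dividing $|B|$. For a unit $u$ of a commutative finite group ring over $\mathbb Z$, write $\log u=j^{-1}\log u^j$, where $j>0$ is chosen with $u^j\equiv1\pmod{p^2}$.

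Let $g\in B$ have order divisible by $p$, and put $A=\langle g\rangle$. Theorem 1.5 holds for every $n=p^r\ge3$, and neither $s$ nor $|G|$ depends on $n$. Hence $\langle\log\tau_A\rangle_{g^{-1}}=0$. Up to $\pm A$, the unit $\tau_A$ is the norm of $\tau_B$ from $\mathbb ZB$ to $\mathbb ZA$. Its logarithm is the trace of $\log\tau_B$, so
$$0=\langle\log\tau_A\rangle_{g^{-1}}=[B:A]\,\langle\log\tau_B\rangle_{g^{-1}} .$$

Thus $\log\tau_B$ is supported on the subgroup $B_{p'}$ of elements of order prime to $p$. Exponentiating, some positive power of $\tau_B$ lies in
$$\mathbb Z_p[B_{p'}]\cap\mathbb ZB=\mathbb Z[B_{p'}].$$
This holds for each prime dividing $|B|$. A common power of $\tau_B$ therefore lies in $\bigcap_p\mathbb Z[B_{p'}]=\mathbb Z$, and equals $\pm1$. So $\tau_B$ has finite order.

Now let $\tau\in K_1(\mathbb ZG)$ represent the image of $\tau(h)$, and let $\chi$ be a complex representation of $G$. By Artin's induction theorem, a positive multiple of $\chi$ is an integral combination of representations induced from one-dimensional characters $\psi$ of cyclic subgroups $B$. The determinant of $\tau$ on such an induced representation is $\psi(\tau_B)$, up to a root of unity. Therefore $\det\chi(\tau)$ is a root of unity.

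It follows that a power of $\tau$ lies in the finite group $SK_1(\mathbb ZG)$. The remaining assertions follow from the facts listed above. ∎

*Proof of Corollary 1.3.* The first statement is Proposition 2.1. If two lens spaces have equivalent presheaves, then Theorem 1.2 gives a simple homotopy equivalence between them. Lens spaces that are simple homotopy equivalent are diffeomorphic [M, §12]. The converse is immediate. ∎

*Proof of Corollary 1.4.* Choose a representative $\tau\in K_1(\mathbb Z[\pi_1M])$ of $\tau(h)$. The matrices of $\rho$ have entries in a finitely generated subring $S\subseteq k$. Let $\mathfrak m$ be a maximal ideal of $S$. The field $S/\mathfrak m$ is finite, so the reduction $\bar\rho$ factors through a finite quotient $G$.

By Theorem 1.2, the image of $\tau$ in $K_1(\mathbb ZG)$ is $\pm a\kappa$, with $a\in G$ and $\kappa\in SK_1(\mathbb ZG)$. By Brauer's lifting theorem [S, Ch. 16], after extending the field, the class of $\bar\rho$ is the reduction of a virtual representation in characteristic zero. Hence $\det\bar\rho(\kappa)=1$. Since also $\det\bar\rho(a)=1$, we obtain
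$$\det\rho(\tau)^2\equiv1\pmod{\mathfrak m}.$$
The maximal ideals of a finitely generated domain have zero intersection, so $\det\rho(\tau)=\pm1$. ∎

**Remark 6.1.** A lens space of dimension at least five with fundamental group of order five is $h$-cobordant to infinitely many manifolds with distinct simple homotopy types [M, §12]. These manifolds all become diffeomorphic after taking the product with $\mathbb R$. By Corollary 1.3 and Theorem 1.2, their presheaves $E_M$ are pairwise inequivalent. An invariant with finitely many values, such as the Dennis trace, cannot show this.

## References

[AFT] D. Ayala, J. Francis and H. L. Tanaka, *Factorization homology of stratified spaces*, Selecta Math. 23 (2017).

[BW] P. Boavida de Brito and M. Weiss, *Manifold calculus and homotopy sheaves*, Homology Homotopy Appl. 15 (2013).

[BHM] M. Bökstedt, W. C. Hsiang and I. Madsen, *The cyclotomic trace and algebraic K-theory of spaces*, Invent. Math. 111 (1993).

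[EH] M. Eastwood and S. Huggett, *Euler characteristics and chromatic polynomials*, European J. Combin. 28 (2007).

[GN] R. Geoghegan and A. Nicas, *Parametrized Lefschetz–Nielsen fixed point theory and Hochschild homology traces*, Amer. J. Math. 116 (1994).

[KP] L. Kenigsberg and N. Porcelli, *Obstructions to homotopy invariance of loop coproduct via parametrised fixed-point theory*, arXiv preprint (2024).

[KK] M. Krannich and A. Kupers, *The Disc-structure space*, Forum Math. Pi 12 (2024).

[LS] R. Longoni and P. Salvatore, *Configuration spaces are not homotopy invariant*, Topology 44 (2005).

[L] J. Lurie, *Higher Algebra* (2017).

[MP1] C. Malkiewich and K. Ponto, *Periodic points and topological restriction homology*, arXiv:1811.12871.

[MP2] C. Malkiewich and K. Ponto, *Smash powers and traces on parametrized spectra: An application of rigidity*, arXiv preprint (2023).

[M] J. Milnor, *Whitehead torsion*, Bull. Amer. Math. Soc. 72 (1966).

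[N] F. Naef, *The string coproduct "knows" Reidemeister/Whitehead torsion*, arXiv preprint (2021).

[NS] F. Naef and P. Safronov, *Simple homotopy invariance of the loop coproduct*, arXiv preprint (2024).

[O] R. Oliver, *Whitehead Groups of Finite Groups*, Cambridge University Press (1988).

[S] J.-P. Serre, *Linear Representations of Finite Groups*, Springer (1977).
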